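\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\sY}{\mathsf Y}
\newcommand{\ee}{\mathbf e}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator*{\E}{\mathbb E}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}
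\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}
\title{Short analytic twists of automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\pi'$ be cusp forms of level one on $\GL_d$ and $\GL_{d'}$, with $d'\le d$. We prove that the coefficients of $L(s,\pi\times\pi')$ cancel, with a power saving, against non-degenerate smooth phases of size $t$ as soon as the sum has length $t^{d'(d-1)/2+\epsilon}$. This is shorter than the square root of the conductor by a factor $t^{d'/2-\epsilon}$. We deduce bounds of Hardy--Littlewood type near the line $\Re s=1$, and improvements of Landau's exponent for sums of Rankin--Selberg coefficients in every rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper asks how short a sum of automorphic coefficients can be and still cancel against a smooth phase of size $t$. For the constant sequence, the derivative tests of Weyl and van der Corput give the answer. For an $L$-function of degree $D$, the functional equation gives cancellation only beyond the length $t^{D/2}$. We prove a derivative test that goes well below this length, for standard and Rankin--Selberg $L$-functions of all degrees.

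\subsection{Setup}
Let $d\ge2$ and $1\le d'\le d$. Fix cuspidal automorphic representations $\pi$ of $\GL_d$ and $\pi'$ of $\GL_{d'}$ over $\Q$, unramified at all finite places and normalized to have trivial central character. Their archimedean components are arbitrary. Write
$$L(s,\pi\times\pi')=\sum_{n\ge1}\lambda(n)n^{-s},\qquad D=dd',\qquad \alpha=\frac{d'(d-1)}2=\frac D2-\frac{d'}2 .$$
If $d'=1$, then $\pi'$ is trivial and the $\lambda(n)$ are the Hecke eigenvalues of $\pi$. Rankin--Selberg theory gives
\begin{equation}\label{trivial}
\sum_{n\le X}|\lambda(n)|\ll X .
\end{equation}

\begin{defn}\label{regular}
Let $\phi$ be a smooth real function on an open interval $I'\subset(0,\infty)$. For $x>0$ with $x^d\in I'$, put
$$\phi^\sharp(x)=\begin{cases}x^{d(d'-1)}\phi'(x^d)^{d'}&\text{if }d'<d,\\ \phi(x^d)&\text{if }d'=d.\end{cases}$$
We call $\phi$ \emph{$r$-regular} if the $r$-th derivative of $\phi^\sharp$ vanishes nowhere.
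\end{defn}

The following examples are checked in Section \ref{examples}. That section also treats Bessel functions, and all real analytic phases for which $\phi^\sharp$ is not a polynomial.

\begin{exmp}
The phase $\frac1{2\pi}\log z$, which gives the twist $n^{it}$, is $r$-regular for every $r\geq 2$.
\end{exmp}

\begin{exmp}
If $d\ge3$, $c\ne0$ and $0<\beta<1/\alpha$, the phase $cz^\beta$ is $r$-regular for every $r\geq 2$.
\end{exmp}

Fix a compact interval $I\subset I'$, and let $V$ be smooth and supported in $I$, with $V^{(j)}\ll_j1$. For $t\ge1$ we consider
$$S(N,t)=\sum_n\lambda(n)\,e\Big(t\phi\Big(\frac nN\Big)\Big)V\Big(\frac nN\Big).$$
By \eqref{trivial} this is $O(N)$.

\begin{thm}\label{main}
Let $r\ge2$ and let $\phi$ be $r$-regular. If $N\ge t^{\alpha+2d^2/r}$, then
$$S(N,t)\ll Nt^{-\delta},\qquad \delta=\frac1{5dr^22^r}.$$
The implied constant depends on $\pi,\pi',\phi,r,I$ and the bounds for the derivatives of $V$.
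\end{thm}

For the examples above we therefore save a power whenever $N\ge t^{\alpha+\epsilon}$. No case of the Ramanujan conjecture is assumed.

For $\GL_2$, Jutila \cite{Jut} obtained cancellation from $N>t^{2/3+\epsilon}$. Peyrot \cite{Pey} introduced analytic trace functions as archimedean counterparts of the twists of Fouvry, Kowalski and Michel \cite{FKM}. Using the method of Munshi \cite{Mun}, he saved $t^{1/8-\epsilon}$ at $N=t$, and he noted that his argument reaches $N>t^{4/5+\epsilon}$. The table lists the smallest exponents $\vartheta$ known to us for which cancellation has been proved from $N>t^{\vartheta+\epsilon}$, for logarithmic or certain monomial phases. Here $\eta_d$ denotes a small positive number.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|c}
$(d,d')$&earlier exponent&Theorem \ref{main}\\ \hline
$(2,1)$&$608/995$, Holowinsky--Munshi--Qi \cite{HMQ}&$1/2$\\
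$(3,1)$&$6/5$, Aggarwal \cite{Agg}, Kumar--Mallesham--Singh \cite{KMS}&$1$\\
$(2,2)$&$8/5$, Huang--Sun--Zhang \cite{HSZ}; $4/3$ for $n^{it}$, by \cite{BJN}&$1$\\
$(3,2)$&$12/5$, Lin--Sun \cite{LS}&$2$\\
$(d,1)$&$d/2-\eta_d$ for $n^{it}$, Nelson \cite{Nel}&$(d-1)/2$\\
$(d,d-1)$&$d(d-1)/2-\eta_d$ for $n^{it}$, Yang \cite{Yang}&$(d-1)^2/2$
\end{tabular}
\end{center}

For $d\ge4$ we know of no earlier power saving below $t^{D/2}$ for a phase other than the logarithm.

\begin{rmk}
The theorem is about the range of $N$. The saving $\delta$ is small, and for long sums in low rank the papers above save more.
\end{rmk}

We give two applications. Hardy and Littlewood showed that the growth exponent of $\zeta(\sigma+it)$ is $o(1-\sigma)$ as $\sigma\to1$, where convexity gives $\frac12(1-\sigma)$. In our setting convexity gives $\frac D2(1-\sigma)$, and we lower the slope by $d'/2$.

\begin{thm}\label{growth}
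For every $\epsilon>0$ there is $\sigma_0<1$ such that, for each fixed $\sigma\in[\sigma_0,1)$,
$$L(\sigma+it,\pi\times\pi')\ll|t|^{(\alpha+\epsilon)(1-\sigma)}\qquad(|t|\ge1).$$
Consequently, the convexity bound in the $t$-aspect can be improved by a power on every line in the open critical strip.
\end{thm}

The classical error term for the sum of the coefficients of an $L$-function of degree $D$ is $x^{(D-1)/(D+1)+\epsilon}$. It goes back to Landau; see Friedlander and Iwaniec \cite{FI}. Huang \cite{Hua} improved it for the Rankin--Selberg square of a $\GL_2$ form. Lin and Sun \cite{LS} did so for $\GL_3\times\GL_2$, assuming the Ramanujan conjecture.

\begin{thm}\label{landau}
Let $d'\ge2$. If $d'<d$, assume that $\lambda(n)\ll_\epsilon n^\epsilon$ for all $\epsilon>0$. Then there is $\eta=\eta(d)>0$ such that
$$\sum_{n\le x}\lambda(n)=x\Res_{s=1}L(s,\pi\times\pi')+O\big(x^{\frac{D-1}{D+1}-\eta}\big).$$
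\end{thm}

\begin{rmk}
Theorem \ref{landau} needs cancellation at the length $t^{(D-1)/2}$. For $d'=1$ this is exactly the endpoint of our range, so we do not improve Landau's exponent for standard $L$-functions.
\end{rmk}

\subsection{Outline of proof of Theorem \ref{main}}
Let $\nu=d(d-1)/2$ and let $h$ be small. The vectors of $\pi_\infty$ of frequency about $1/h$ behave like functions on $\R^\nu$ with Planck constant $h$. Evaluating the corresponding cusp forms at a lattice $L\subset\R^d$ gives a vector $\theta_\pi(L)$ in a space of dimension about $h^{-\nu}$. Write $N=h^{-\nu}Y^d$.

If $d'=d$, Rankin--Selberg unfolding expresses $S(N,t)/N$ as an average of normalized inner products
$$\E_{u\in L,\ |u|\asymp1}\big\langle M(u)\theta_{\pi'}(L),\theta_\pi(L)\big\rangle$$
over lattices of covolume about $Y^{-d}$. Each $M(u)$ is a unitary operator carrying the phase, so Cauchy--Schwarz gives exactly the trivial bound. It is therefore enough to save a power in the operator norm of $\E_uM(u)$. If $Y$ is a small power of $t$, the points $u$ can be arranged in arithmetic progressions with a small step. If $th$ is a small negative power of $t$, van der Corput differencing along a progression works as it does for scalars, because each commutator gains a factor $th$. These two conditions can be met when $N>t^{\nu+\epsilon}$.

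If $d'<d$, the second vector is a Whittaker series built from $\pi'$ and the phase. It is not automorphic on $\GL_d$, but it is a sum over integer matrices, and it is unchanged when a lattice vector is added to row number $d'$. When $t^{d'}=h^{-d}$, these translations act by unitary operators of the same kind as above. We average over them, remove the Whittaker series by Cauchy--Schwarz, and use the same differencing. The condition is now $N>h^{-\nu}t^\epsilon=t^{\alpha+\epsilon}$.

Several ingredients are borrowed. The unfolding is that of Jacquet and Shalika \cite{JS}. Estimating an automorphic functional on many vectors at once goes back to Bernstein and Reznikov \cite{BR}. The microlocal view of representations is that of Nelson and Venkatesh \cite{NV}, and Nelson \cite[\S8]{Nel} uses it in the Kirillov model. Van der Corput's method was applied to periods by Venkatesh \cite{Ven}, and to the lattice sums defining mirabolic Eisenstein series by Blomer \cite{Blo}. Its Hilbert space form is standard in ergodic theory \cite{Ber}.

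\subsection{Notations}
We write $e(x)=e^{2\pi ix}$, and $\E_{c\le C}$ for the average over the integers $1\le c\le C$. Elements of $\R^d$ are rows, and $\ee=(0,\dots,0,1)$. Inner products are linear in the first variable. The letter $J$ denotes a large constant, and $O(h^\infty)$ means $O_J(h^J)$ for every $J$. We assume throughout that $t$ is large.

\section{Oscillatory families of operators}\label{operators}
Let $\kappa>0$ be small. For the rest of the paper we put
\begin{equation}\label{parameters}
h=\kappa^{r+1/2},\qquad H=\lfloor\kappa^{-1/(4r)}\rfloor,\qquad C=\lfloor\kappa^{-3/4}\rfloor,\qquad\omega=\kappa^{1/8}.
\end{equation}
Thus $H\kappa\le\kappa^{1/2}$, $C\kappa\le\omega^2$ and $\omega\le1/H$.

Let $\cS$ be the space of smooth functions $a(y,\eta)$ on $\R^{2\nu}$ with all derivatives bounded. Let $\Op a$ be the Weyl quantization $a^w(y,-ih\partial)$. For a symbol, $a=O(\epsilon)$ means that every derivative is $O(\epsilon)$, including derivatives in any displayed real parameters. We use the following facts \cite[Chapter 4]{Zwo}, for $a,b=O(1)$.
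\begin{enumerate}
\item $\|\Op a\|\ll1$ on $L^2(\R^\nu)$, and $(\Op a)^*=\Op\bar a$.
\item $\Op a\Op b$ has a symbol which is $O(1)$, and which is $O(h^\infty)$ away from the intersection of the supports.
\item $\frac ih[\Op a,\Op b]=\Op(\{a,b\}+O(h))$.
\item If $|a|\gg1$ everywhere and $h$ is small, then $\|(\Op a)^{-1}\|\ll1$.
\end{enumerate}
Let $A=\Op a$ and $Z=\Op b$, with $|\Lambda|h\ll\omega$ and $\Lambda\Im a=O(1)$. Taylor's formula gives
\begin{equation}\label{taylor}
e^{i\Lambda A}Ze^{-i\Lambda A}=\sum_{j<J}\frac{(i\Lambda)^j}{j!}\ad_A^jZ+O(\omega^J)
\end{equation}
in operator norm. The symbol of the $j$-th term is $O(|\Lambda h|^j)$, and it is $O(h^\infty)$ away from the support of $b$.

Let $\epsilon_0>0$ be a small constant, to be chosen in Section \ref{proof}. Put
$$\BB=\{y\in\R^\nu:|y|<4\epsilon_0\},\qquad\cO=\{(y,\eta):|y|,|\eta|<2\epsilon_0\}.$$
Fix real smooth functions $\chi\ne0$ and $\chi_1$, supported in $|y|\le\epsilon_0$ and $|y|\le3\epsilon_0$ respectively, with $\chi_1=1$ on $|y|\le2\epsilon_0$. The operators
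$$B=\chi(-ih\partial)\chi(y),\qquad B_1=\chi_1(-ih\partial)\chi_1(y)$$
map distributions on $\BB$ to $L^2(\R^\nu)$. We call a family of distributions $\theta$ on $\BB$ \emph{moderate} if $|\langle f,\theta\rangle|\ll h^{-J}\|f\|_{C^J}$ for some fixed $J$ and all $f\in C_c^\infty(\BB)$. We write
$$\|\theta\|_*=1+\|B_1\theta\|.$$
The symbol $V_1$ will denote multiplication by a function on $\BB$ whose derivatives are $O(1)$. For moderate $\theta$, fact (2) gives
\begin{equation}\label{nest}
BV_1\theta=BV_1B_1\theta+O(h^\infty),\qquad\|BV_1\theta\|\ll\|\theta\|_* .
\end{equation}

A \emph{differential operator} will mean $\sP=\sum_{|\beta|\le d}c_\beta(y,h)(-ih\partial)^\beta$ on $\BB$. We write $\sP=O(\epsilon)$ if all derivatives of the $c_\beta$ in $y$ are $O(\epsilon)$. If $p$ is the Weyl symbol of $\sP$, we define the bounded self-adjoint operator
$$[\sP]=\Op\big(\chi_1(y)\chi_1(\eta)\Re p\big).$$

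\begin{lemma}\label{transport}
Let $\epsilon\ll\omega$, and let $\sP=O(\epsilon)$ be a differential operator with $\sP-\sP^*=O(\epsilon h)$. Let $(\theta_s)_{0\le s\le1}$ be a moderate family such that
$$\frac{\mathrm d}{\mathrm ds}\langle f,\theta_s\rangle=\frac ih\langle\sP f,\theta_s\rangle\qquad(f\in C_c^\infty(\BB)).$$
Then $BV_1\theta_1=e^{-i[\sP]/h}BV_1\theta_0+O(\epsilon\|\theta_0\|_*+h^\infty)$ in $L^2(\R^\nu)$.
\end{lemma}

\begin{proof}
Put $A=\Op(\chi_1(y)\chi_1(\eta)p)$. For $\|f\|\le1$ let
$$f_s=B_1^*e^{i(1-s)A/h}(BV_1)^*f\in C_c^\infty(\BB).$$
Then
$$\frac{\mathrm d}{\mathrm ds}\langle f_s,\theta_s\rangle=\frac ih\big\langle(\sP B_1^*-B_1^*A)e^{i(1-s)A/h}(BV_1)^*f,\theta_s\big\rangle .$$
The operator $\sP B_1^*-B_1^*A$ maps $L^2$ to $C_c^J(\BB)$ with norm $h^{-O(1)}$, and its symbol is $O(h^\infty)$ on compact subsets of $\cO$. Move $(BV_1)^*$ to the left of the exponential by \eqref{taylor}. The symbols that arise are negligible away from $|y|,|\eta|\le\epsilon_0$, so the derivative is $O(h^\infty)$. Comparing $s=0$ with $s=1$ and using \eqref{nest}, we get
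$$BV_1\theta_1=BV_1e^{-iA^*/h}B_1\theta_0+O(h^\infty).$$
Since $A^*-[\sP]=O(\epsilon h)$, we have $e^{-iA^*/h}=e^{-i[\sP]/h}+O(\epsilon)$. The latter exponential commutes with $BV_1$ up to $O(\epsilon)$. We conclude by \eqref{nest}.
\end{proof}

The next lemma is the $r$-th derivative test for operators.

\begin{lemma}\label{vdc}
Let $a(x)=O(1)$, $0\le x\le2C\kappa$, be a family of real symbols with $|\partial_x^ra|\gg1$ on $\cO$. Let $\Lambda=j\kappa/h$ with $1\le|j|\le H$. Then
$$\Big\|\E_{c\le C}e^{i\Lambda\Op a(c\kappa)}B\Big\|\ll H^{-2^{1-r}}.$$
\end{lemma}

\begin{proof}
Choose $\chi_2\in C_c^\infty(\cO)$ with values in $[0,1]$, equal to $1$ near $|y|,|\eta|\le\epsilon_0$. Replace $a$ by $\chi_2a+(1-\chi_2)a(x;0,0)$. By Duhamel's formula and \eqref{taylor}, this changes $e^{i\Lambda\Op a}B$ by $O(h^\infty)$. As $\partial_x^ra$ has constant sign on $\cO$, we now have $|\partial_x^ra|\gg1$ everywhere. We will prove the bound without the factor $B$.

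Say that a $C^1$ family $M(x)$ of unitary operators has \emph{type} $(\lambda,\ell)$ if, for every $J$, there is a real symbol $b(x)=\partial_x^\ell a(x)+O(\kappa^{1/2})$ such that
\begin{equation}\label{type}
M'(x)=i\lambda A(x)M(x),\qquad\|A(x)-\Op b(x)\|\ll h^J .
\end{equation}
The family $e^{i\Lambda\Op a(x)}$ has type $(\Lambda,1)$. Indeed, for it
$$A(x)=\int_0^1e^{i\sigma\Lambda\Op a}\Op(\partial_xa)\,e^{-i\sigma\Lambda\Op a}\dd\sigma,$$
and \eqref{taylor} applies with $|\Lambda|h\le\kappa^{1/2}$.

Suppose that $M$ has type $(\lambda,\ell)$ with $|\lambda|\le|\Lambda|$, and let $\kappa\le s\le H\kappa$. We claim that $M_1(x)=M(x+s)M(x)^{-1}$ has type $(\lambda s,\ell+1)$. We have
$$M_1'M_1^{-1}=i\lambda\big(A(x+s)-M_1A(x)M_1^{-1}\big).$$
Put $R_\sigma=M(x+s)M(x+\sigma)^{-1}$, so that $R_0=M_1$ and $R_s=1$. For every bounded operator $Z$,
$$R_\sigma ZR_\sigma^{-1}=Z+i\lambda\int_\sigma^sR_\tau[A(x+\tau),Z]R_\tau^{-1}\dd\tau .$$
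Iterate this identity, starting from $Z=\Op b(x)$ and replacing $A$ by $\Op b$ each time. Each step gains a factor $|\lambda|hs$. After a bounded number of steps the remainder is smaller than any prescribed power of $h$. Up to such an error,
$$M_1A(x)M_1^{-1}=\Op\big(b(x)+O(|\lambda|hs)\big),$$
with a real symbol. The claim follows, since $(b(x+s)-b(x))/s=\partial_xb+O(s)$.

For unitary operators $M_c$, van der Corput's inequality reads
\begin{equation}\label{inequality}
\Big\|\E_{c\le C}M_c\Big\|^2\ll\frac1H+\max_{1\le j'\le H}\Big\|\E_{c\le C}M_{c+j'}M_c^{-1}\Big\| .
\end{equation}
To see this, replace $M_c^*$ by $\E_{j'\le H}M_{c+j'}^*$, apply the average to a unit vector, and use Cauchy--Schwarz in $c$. The boundary terms are $O(H/C)=O(1/H)$.

After $r-1$ applications of \eqref{inequality}, we are left with families $M$ of type $(\lambda,r)$, where
$$|\lambda|\kappa=|j|j_1\cdots j_{r-1}\frac{\kappa^{r+1}}h\in[\kappa^{1/2},\kappa^{1/4}].$$
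For these, $\Op b(x)$ is invertible, and its inverse and the derivative of its inverse are bounded. By \eqref{type} and integration by parts, $\int_0^{C\kappa}M(x)\dd x\ll1/|\lambda|$. Comparing the sum with the integral gives
$$\Big\|\E_{c\le C}M(c\kappa)\Big\|\ll\frac1{C\kappa|\lambda|}+|\lambda|\kappa\ll\kappa^{1/4}\le\frac1H .$$
Taking $r-1$ square roots proves the lemma.
\end{proof}

\section{Analysis of the Kirillov model}\label{kirillov}
Let $G=\GL_d(\R)$ and $\Gamma=\GL_d(\Z)$. Let $P\subset G$ consist of the matrices with last row $\ee$, and give it right Haar measure. Let $U$ be the upper unipotent group, and $\psi(n)=e(\sum_jn_{j,j+1})$. Let $\cM_j$ be the set of matrices $m=\diag(m_1,\dots,m_d)$ of positive integers such that $m_d\mid\cdots\mid m_1$ and $m_l=1$ for $l>j$. Put $\rho_d(m)=\prod_{j<l\le d}(m_j/m_l)^{1/2}$.

A smooth vector $v\in\pi_\infty$ has a Whittaker function $W_v$, and gives a cusp form $\cF_v$ on $\Gamma\backslash G$ that is invariant under scalars. For a function $a$ on $\cM_{d-1}$ and a function $W$ with $W(ng)=\psi(n)W(g)$, put
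$$\Theta_aW(g)=\sum_{m\in\cM_{d-1}}\ \sum_{\gamma\in U(\Z)\backslash P(\Z)}\frac{a(m)}{\rho_d(m)}W(m\gamma g).$$
The Fourier expansion of Piatetski-Shapiro and Shalika is $\cF_v=\Theta_{A_\pi}W_v$. The coefficients $A_\pi(m)$ are products of Schur polynomials in the Satake parameters. They are defined on $\cM_d$ and satisfy $A_\pi(lm)=A_\pi(m)$ for scalars $l$. Moreover $A_{\tilde\pi}=\overline{A_\pi}$, and
\begin{equation}\label{coefficients}
\lambda(n)=\sum_{m\in\cM_{d'},\ \det m=n}A_\pi(m)A_{\pi'}(m),\qquad\sum_{m\in\cM_d,\ \det m\le X}|A_\pi(m)|^2\ll X .
\end{equation}
Here $A_{\pi'}$ is evaluated on the first $d'$ entries of $m$; see \cite{JS}. We also need the following facts.
\begin{enumerate}
\item[(K1)] The invariant norm on $\pi_\infty$ is $\|v\|^2=\int_{U\backslash P}|W_v|^2$ \cite{JS,Bar}.
\item[(K2)] Every smooth $(U,\psi)$-equivariant function on $P$ with compact support modulo $U$ equals $W_v|_P$ for a smooth vector $v$ \cite[Proposition 5]{Jac}.
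\item[(K3)] $\sup|\cF_v|$ is bounded by a fixed Sobolev norm of $v$. This follows from the boundedness of cusp forms and the closed graph theorem.
\end{enumerate}
The vector in (K2) is unique by (K1). It depends continuously on the function, again by the closed graph theorem.

Let $\Omega$ be the group of lower triangular matrices in $P$ with positive diagonal. Then $U\Omega$ is open in $P$. Identify $\Omega$ with $\R^\nu$ so that the identity goes to $0$ and right Haar measure goes to Lebesgue measure. Put
$$a_h=\diag(h^{1-d},\dots,h^{-1},1),\qquad\det a_h=h^{-\nu}.$$
For $f\in C_c^\infty(\Omega)$, define $W_f$ on $P$ by $W_f(na_hy)=c_h\psi(n)f(y)$, and by zero outside $U\Omega$. We choose $c_h>0$ so that $\|W_f\|=\|f\|$; it is a constant times a power of $h$. Let $\iota f\in\pi_\infty$ be the vector given by (K2).

Give the matrix unit $E_{jl}$ the weight $1+j-l$, and put $\partial_{jl}W(g)=\frac{\mathrm d}{\mathrm ds}W(e^{sE_{jl}}g)|_{s=0}$. For $j<d$, the operator $\frac{h^{1+j-l}}{2\pi i}\partial_{jl}$, applied to $W_f$ at the points $a_hy$, acts on $f$ as
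$$\sQ_{jl}=\begin{cases}\frac h{2\pi i}\partial_{jl}&\text{if }l\le j,\\1&\text{if }l=j+1,\\0&\text{if }l>j+1.\end{cases}$$
The next lemma supplies the last row. Its algebraic part is a form of a result of Kostant \cite{Kos}. The \emph{leading symbol} of an operator is its symbol at $h=0$.

\begin{lemma}\label{lie}
There are non-commutative polynomials $\beta_l$ in the $\partial_{jk}$, $k\le j<d$, of weight at most $1+d-l$, such that $\partial_{dl}W_v=\beta_lW_v$ for all $v$. Let $\sQ_{dl}=O(1)$ be the differential operator by which $\frac{h^{1+d-l}}{2\pi i}\beta_l$ acts on $f$. Let $\mu_0(y,\eta)$ be the matrix whose $(l,j)$ entry is the leading symbol of $\sQ_{jl}$. Then $\mu_0$ is real, nilpotent and independent of $\pi$. For $X\in\mathfrak{gl}_d(\R)$ we have
\begin{equation}\label{action}
X\iota f=\frac ih\,\iota\sP_Xf,\qquad\sP_X=2\pi\sum_{j,l}(yXy^{-1})_{jl}\sQ_{jl}.
\end{equation}
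\end{lemma}

\begin{proof}
The weights filter the enveloping algebra, and a commutator lowers the weight by one. The functional $v\mapsto W_v(1)$ is annihilated by the right ideal generated by the $E_{jl}-\mathrm d\psi(E_{jl})$, $j<l$. By Poincar\'e--Birkhoff--Witt, the associated graded space of the quotient by this ideal is the polynomial ring in variables $x_{jl}$, $l\le j$. Complete these to a matrix $x$ by putting $x_{j,j+1}=2\pi i$ and $x_{jl}=0$ for $l>j+1$.

The central element $Z_n=\sum E_{j_1j_2}E_{j_2j_3}\cdots E_{j_nj_1}$ has weight $n$ and symbol $\tr x^n$. This symbol is $n(2\pi i)^{n-1}x_{d,d+1-n}$ plus a polynomial that involves no $x_{dl}$ with $l\le d+1-n$. So the symbols of $Z_1,\dots,Z_d$, together with the $x_{jk}$ with $j<d$, generate the ring. By induction on the weight, $E_{dl}$ is congruent to a polynomial of weight at most $1+d-l$ in the $Z_n$ and the $E_{jk}$, $k\le j<d$.

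The $Z_n$ act by scalars, which gives $\beta_l$. The terms involving some $Z_n$ contribute $O(h)$ to $\sQ_{dl}$. Hence the last column of $\mu_0$ is the unique solution of the triangular system $\tr\mu_0^n=0$, $1\le n\le d$. This proves the assertions about $\mu_0$.

Finally, $W_{Xv}(g)=\sum(gXg^{-1})_{jl}\partial_{jl}W_v(g)$. By what we have shown, the right side involves only derivatives along $P$. So $X$ does not enlarge the support of $W_v|_P$. Taking $g=a_hy$ and using $a_hE_{jl}a_h^{-1}=h^{j-l}E_{jl}$ gives \eqref{action}.
\end{proof}

The operator $\sP_X$ is symmetric. Its leading symbol is $2\pi\tr(X\mu)$, where $\mu=y^{-1}\mu_0y$. Modulo $h$, the map $Z\mapsto-\frac ih[\sP_X,Z]$ acts on symbols as a vector field $\mathcal H_X$. From $\frac ih[\sP_X,\sP_{X'}]=\sP_{[X,X']}$ we get
\begin{equation}\label{flow}
\mathcal H_X\mu=[X,\mu].
\end{equation}

Let $\mu_*$ be the matrix with ones just below the diagonal and zeros elsewhere. It is the value of $\mu$ at the centre of $\cO$. Suppose that a nilpotent matrix $\mu_0$ has the same first $d-1$ columns as $w+\mu_*$, with $w$ a scalar. Expanding $\det(w-\mu_0)=w^d$ along the first row gives
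\begin{equation}\label{corner}
(\mu_0)_{1d}=-w^d .
\end{equation}

For $k,u\in\R^d$ we define two determinants by listing their rows:
$$\Delta_0(u,\mu)=\det(u\mu^{d-1};\dots;u\mu;u),\qquad\Delta_1(k,u,\mu)=\det(k;u\mu^{d-2};\dots;u\mu;u).$$
Both are invariant under $(k,u,\mu)\mapsto(ks^{-1},us^{-1},s\mu s^{-1})$ for $s\in\SL_d(\R)$.

\begin{lemma}\label{determinants}
For $\mu=\mu(y,\eta)$ we have $\Delta_0(\ee,\mu)=\det y$ and $\Delta_1(k,\ee,\mu)=(ky^{-1})_1\det y$. For $k_*=(1,\dots,1)$ and small $x$ we have
$$\Delta_0(\ee+xk_*,\mu_*)=(1+x)^d,\qquad\Delta_1(k_*,\ee+xk_*,\mu_*)=1 .$$
\end{lemma}

\begin{proof}
We have $\ee\mu^j=\ee\mu_0^jy$, and the rows $\ee\mu_0^{d-1},\dots,\ee$ form an upper unipotent matrix. This gives the first two formulae.

Next, $k_*=\ee(1-\mu_*)^{-1}$. So $\ee+xk_*=\ee q$, where $q=(1+x-\mu_*)(1-\mu_*)^{-1}$. This matrix commutes with $\mu_*$ and has determinant $(1+x)^d$, which gives the third formula. The last determinant is $\det q$ times the first coordinate of $k_*q^{-1}=\ee(1+x-\mu_*)^{-1}$, and that coordinate is $(1+x)^{-d}$.
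\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
We fix $\kappa$, and with it the parameters \eqref{parameters}, by requiring
$$t^{d'}=h^{-d}\quad\text{if }d'<d,\qquad\qquad t=\kappa/h\quad\text{if }d'=d .$$
Define $Y$ by $N=h^{-\nu}Y^d$. In the first case $h^{-\nu}=t^\alpha$ and $\kappa^{-d-1}\le t^{d/r}$. In the second, $h^{-\nu}=t^\alpha\kappa^{-\nu}$ and $\kappa^{-\nu-d-1}\le\kappa^{-d^2}\le t^{2d^2/r}$. In both cases, therefore,
\begin{equation}\label{sizes}
(\kappa Y)^{-d}\le\kappa .
\end{equation}
Also $H^{-2^{-r}}\ll t^{-\delta}$, since $4r(r+\frac12)\le5r^2$. So it suffices to prove $S(N,t)\ll NH^{-2^{-r}}$.

If $d'<d$, we may assume that $N\le t^{D+1}$. Indeed, the $L$-function is then entire, and Mellin inversion, Plancherel's formula and the convexity bound give $S(N,t)\ll N^{1/2}t^{1/2+D/4+\epsilon}$. This suffices for larger $N$. Finally, we replace $\pi$ by $\tilde\pi$, so that $\overline{A_\pi}$ takes the place of $A_\pi$ in the formula \eqref{coefficients} for $\lambda(n)$.

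Choose a compact interval $I_1\subset I'$ whose interior contains $I$. Put
$$z(g)=\frac1{Y^d|\det g|},\qquad\cR=\{g\in\Gamma\backslash G:z(g)\in I_1\},$$
and let $\cR_P\subset P(\Z)\backslash P$ be defined by the same condition. With $\Psi(z)=z\phi'(z)$, set
$$\Upsilon_z(k,u,\mu)=\begin{cases}\Psi\big(z\Delta_0(u,\mu)\big)^{d'}\Delta_1(k,u,\mu)/\Delta_0(u,\mu)&\text{if }d'<d,\\ \phi\big(z\Delta_0(u,\mu)\big)&\text{if }d'=d.\end{cases}$$
By Lemma \ref{determinants}, $\Upsilon_z(k_*,\ee+xk_*,\mu_*)$ equals $z\phi^\sharp(z^{1/d}(1+x))$ in the first case and $\phi^\sharp(z^{1/d}(1+x))$ in the second. Since $\phi$ is $r$-regular, we can choose $\epsilon_0$ so small that
\begin{equation}\label{nondegenerate}
\Big|\frac{\mathrm d^r}{\mathrm dx^r}\Big|_{x=0}\Upsilon_z\big(k,u+xk,\mu(y,\eta)\big)\Big|\gg1
\end{equation}
whenever $z\in I_1$, $|k-k_*|\le\epsilon_0$, $|u-\ee|\le\epsilon_0$ and $(y,\eta)\in\cO$. We also arrange that $z\det y$ stays in a compact subset of $I'$ for $z\in I_1$ and $y\in\BB$.

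\subsection{Summation formulae}
For $g\in\Gamma\backslash G$ and $p\in P(\Z)\backslash P$, define distributions on $\BB$ by
$$\langle f,\theta_\pi(g)\rangle=\cF_{\iota f}(g),\qquad\langle f,\theta_a(p)\rangle=\Theta_aW_f(p).$$
Thus $\theta_\pi=\theta_{A_\pi}$ on $P$. By (K3) and \eqref{action}, the whole family $\theta_\pi(g)$ is moderate. If $m\gamma p\in Ua_hy$, then $\det m=Nz(p)\det y$. Hence
\begin{equation}\label{multiplier}
\langle f,\theta_b(p)\rangle=\big\langle K_1(z(p)\det y)f,\theta_a(p)\big\rangle\qquad\text{if }b(m)=a(m)K_1\Big(\frac{\det m}N\Big),
\end{equation}
for any function $K_1$ that is smooth on $I'$.

Integrating over the columns of $U$ from right to left shows that the Fourier coefficient of $\Theta_aW$ against the character $n\mapsto\psi(mnm^{-1})$ is $a(m)\rho_d(m)^{-1}W(mp)$. Unfold $\Theta_bW$ and substitute $p\mapsto m^{-1}p$, which multiplies the measure on $U\backslash P$ by $\rho_d(m)^2/\det m$. For bounded $w$ with compact support in $(0,\infty)$, this gives
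\begin{equation}\label{parseval}
\int_{P(\Z)\backslash P}\Theta_aW\,\overline{\Theta_bW}\,w(|\det p|)\dd p=\sum_m\frac{a(m)\overline{b(m)}}{\det m}\int_{U\backslash P}|W|^2\,w\Big(\frac{|\det p|}{\det m}\Big)\dd p .
\end{equation}
This holds for $W=W_f$ and arbitrary $a,b$. It also holds for $W=W_v$ and $a=b=A_\pi$, as in \cite{JS}.

Let $f_\eta(y)=\chi(y)e^{i\eta\cdot y/h}$. Plancherel's formula says that
\begin{equation}\label{plancherel}
\langle B\theta,B\theta'\rangle=(2\pi h)^{-\nu}\int\chi(\eta)^2\,\overline{\langle f_\eta,\theta\rangle}\langle f_\eta,\theta'\rangle\dd\eta ,
\end{equation}
and likewise for $B_1$. Combining this with \eqref{parseval}, we obtain
\begin{equation}\label{pairing}
\int_{\cR_P}\langle B\theta_a(p),B\theta_b(p)\rangle\dd p=h^{-\nu}\sum_m\frac{\overline{a(m)}b(m)}{\det m}\,w_0\Big(\frac{\det m}N\Big),
\end{equation}
where
$$w_0(x)=(2\pi)^{-\nu}\|\chi\|^2\int_{x/\det y\in I_1}\chi(y)^2\dd y .$$
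The function $w_0$ is bounded, is supported in a compact subset of $I'$, and equals a constant $c_0>0$ on $I$. There is a similar formula for $B_1$.

Let $L_g=\Z^dg$. For $u\ne0$ choose $s_u\in\SL_d(\R)$ measurably, with $\ee s_u=u$. Near $\ee$ we take $s_u=\exp X_u$, with $X_u$ smooth and $X_\ee=0$. In the coordinates $g=ps_u$, Haar measure is $|\det p|^{-1}\dd p\dd u$. Since $\Gamma$ permutes the primitive vectors transitively, with stabilizer $P(\Z)$, we have
\begin{equation}\label{unfold}
\int_{\Gamma\backslash G}\sum_{0\ne u\in L_g}F(g,u)|\det g|\dd g=\sum_{l\ge1}\frac1{l^d}\int_{\R^d}\int_{P(\Z)\backslash P}F(l^{-1}ps_u,u)\dd p\dd u .
\end{equation}
The $l$-th term comes from the vectors $u$ that are $l$ times a primitive vector. Together with \eqref{parseval}, \eqref{coefficients} and (K1), this gives
\begin{equation}\label{siegel}
\int_{|\det g|\asymp M}\sum_{0\ne u\in L_g}|\cF_{v(u)}(g)|^2|\det g|\dd g\ll\int_{\R^d}\|v(u)\|^2\dd u
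\end{equation}
for any $M>0$ and any family of smooth vectors $v(u)$. Indeed, for fixed $u$ and $p$ one sums $|A_\pi(m)|^2/\det m$ over those $m\in\cM_d$ whose determinant lies in $O(1)$ dyadic intervals.

Fix a smooth function $\Phi_0\ge0$ of integral $1$, supported in the unit ball, and put $\Phi(u)=\omega^{-d}\Phi_0((u-\ee)/\omega)$. Define a measure $\mathfrak m$ on pairs $(g,u)$ by
$$\int F\dd\mathfrak m=\int_\cR\sum_{u\in L_g}\Phi(u)F(g,u)|\det g|\dd g .$$
Its mass is $O(1)$. By \eqref{plancherel} and \eqref{siegel}, and since the Petersson norm is proportional to $\|v\|$,
\begin{equation}\label{mass}
\int_\cR\|\theta_\pi(g)\|_*^2\dd g\ll h^{-\nu},\qquad\int\|\theta_\pi(gs_u^{-1})\|_*^2\dd\mathfrak m\ll h^{-\nu}.
\end{equation}

\subsection{Analysis of the lattice sums}
For $|u-\ee|\le3\omega$, apply Lemma \ref{transport} to the family $\theta_\pi(ge^{-sX_u})$, with $\sP=-\sP_{X_u}$. This gives
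\begin{equation}\label{move}
BV_1\theta_\pi(gs_u^{-1})=T_uBV_1\theta_\pi(g)+O(\omega\|\theta_\pi(g)\|_*),\qquad T_u=e^{i[\sP_{X_u}]/h}.
\end{equation}
Replacing $\pi$ by another representation of $\GL_d$ changes $\sP_{X_u}$ by $O(\omega h)$, and hence $T_u$ by $O(\omega)$. So we may use the same $T_u$ for both.

Call $g\in\cR$ \emph{good} if every point of $\R^d$ is within $\epsilon_0\kappa$ of $L_g$, and \emph{bad} otherwise. For good $g$, choose measurably a vector $k_g\in L_g$ with $|k_g/\kappa-k_*|\le\epsilon_0$.

\begin{lemma}\label{bad}
We have $\int_{g\text{ bad}}\|B\theta_\pi(gs_u^{-1})\|^2\dd\mathfrak m\ll\kappa h^{-\nu}$.
\end{lemma}

\begin{proof}
If $g$ is bad, the transference theorem of the geometry of numbers gives a non-zero vector of length $O(1/\kappa)$ in the dual lattice $L_g^*$. By Poisson summation,
$$|\det g|\sum_{u\in L_g}\Phi(u)\ll\sum_{w\in L_g^*}(1+\omega|w|)^{-d-1}\ll\sum_{0\ne w\in L_g^*}(1+\kappa|w|)^{-d-1}=:\Xi(g).$$
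The map $g\mapsto{}^tg^{-1}$ exchanges $L_g$ with $L_g^*$, and $\pi$ with $\tilde\pi$. So \eqref{siegel}, with $M=Y^d$, gives
$$\int_\cR\Xi(g)|\cF_v(g)|^2\dd g\ll(\kappa Y)^{-d}\|v\|^2 .$$
Similarly, \eqref{unfold} gives $\int_\cR\Xi\ll(\kappa Y)^{-d}$. By \eqref{move}, the integrand in the lemma is $O(\|\theta_\pi(g)\|_*^2)$. The result now follows from \eqref{plancherel} and \eqref{sizes}.
\end{proof}

All of our saving comes from the following estimate, which holds for each good lattice separately.

\begin{prop}\label{key}
Let $g$ be good. Let $q(u)=O(1)$, $|u-\ee|\le3\omega$, be a family of real symbols such that
$$q(u)=2\pi\Upsilon_{z(g)}\big(\kappa^{-1}k_gs_u^{-1},\ee,\mu\big)+o(1)\quad\text{on }\cO,$$
with all derivatives and uniformly in $g$. Let $\Lambda=j\kappa/h$ with $1\le|j|\le H$. Let $\pi_1=\pi$, or let $d'=d$ and $\pi_1=\pi'$. Then
\begin{multline*}
|\det g|\sum_{u\in L_g}\Phi(u)\big\langle e^{i\Lambda\Op q(u)}B\theta_\pi(gs_u^{-1}),BV_1\theta_{\pi_1}(gs_u^{-1})\big\rangle\\
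\ll H^{-2^{1-r}}\|\theta_\pi(g)\|_*\|\theta_{\pi_1}(g)\|_* .
\end{multline*}
Here $V_1$ may depend on $g$, but not on $u$.
\end{prop}

\begin{proof}
Write $k=k_g$. A good lattice has $O(\omega^d/|\det g|)$ points with $|u-\ee|\le3\omega$. By \eqref{move} and \eqref{nest}, it therefore suffices to prove that
\begin{equation}\label{goal}
|\det g|\Big\|\sum_{u\in L_g}\Phi(u)M(u)B\Big\|\ll H^{-2^{1-r}},\qquad M(u)=\exp\big(i\Lambda T_u^{-1}\Op q(u)\,T_u\big).
\end{equation}
Substitute $u\mapsto u+ck$ and average over $c\le C$. Since $C\kappa\le\omega^2$, we have $\Phi(u+ck)=\Phi(u)+O(\omega^{1-d})$. So the left side of \eqref{goal} is
$$\ll\omega+\max_{|u-\ee|\le\omega}\Big\|\E_{c\le C}M(u+ck)B\Big\| .$$

Apply \eqref{taylor}, with $J>r$ so large that $\omega^J\le h^2$. We obtain
$$T_u^{-1}\Op q(u)\,T_u=\Op a(u)+O(h^2)$$
for a real family $a(u)=O(1)$. Hence $M(u)=e^{i\Lambda\Op a(u)}+O(h)$. On $\cO$,
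$$a(u)=\sum_{l<J}\frac1{l!}\mathcal H_{X_u}^lq(u)+O(h).$$
By \eqref{flow}, the flow of $\mathcal H_{X_u}$ for unit time replaces $\mu$ by $s_u\mu s_u^{-1}$. Taylor's formula and the invariance of $\Delta_0$ and $\Delta_1$ now give
$$a(u)=2\pi\Upsilon_{z(g)}(k/\kappa,u,\mu)+o(1)\quad\text{on }\cO,$$
together with the derivatives in $u$ of order at most $r$. By \eqref{nondegenerate}, Lemma \ref{vdc} applies to the family $x\mapsto a(u+xk/\kappa)$. This proves \eqref{goal}.
\end{proof}

\subsection{The case $d'=d$}
Put $K_1(z)=zV(z)e(t\phi(z))$. For each $g$ we regard $K_1$ and $\phi$ as functions of $y$, by evaluating them at $z(g)\det y$. We claim that
\begin{equation}\label{equal}
\int\big\langle B\theta_\pi(gs_u^{-1}),B\overline{K_1}\theta_{\pi'}(gs_u^{-1})\big\rangle\dd\mathfrak m=c_0h^{-\nu}\frac{S(N,t)}N .
\end{equation}
Indeed, in the $l$-th term of \eqref{unfold} we have $\theta_\pi(gs_u^{-1})=\theta_\pi(p)$ and $z(g)=l^dz(p)$. By \eqref{multiplier} and \eqref{pairing}, with $N/l^d$ in place of $N$, this term equals
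$$c_0h^{-\nu}\sum_{m\in\cM_{d-1}}\frac{\overline{A_\pi(m)}A_{\pi'}(m)}{l^d\det m}K_1\Big(\frac{l^d\det m}N\Big).$$
The matrices $lm$ run through $\cM_d$, so \eqref{equal} follows.

Apply Lemma \ref{transport} to the family $e(-st\phi)\theta_{\pi'}(gs_u^{-1})$. Here $\sP$ is multiplication by $2\pi\kappa\phi$. With $V_1=\overline{K_1}e(t\phi)$ we get
$$B\overline{K_1}\theta_{\pi'}(gs_u^{-1})=e^{-i\kappa[2\pi\phi]/h}BV_1\theta_{\pi'}(gs_u^{-1})+O\big(\kappa\|\theta_{\pi'}(gs_u^{-1})\|_*\big).$$
By Lemma \ref{determinants}, the symbol of $[2\pi\phi]$ satisfies the hypothesis of Proposition \ref{key}. We use that proposition, with $j=1$, for the good lattices in \eqref{equal}, and Lemma \ref{bad} for the bad ones. By Cauchy--Schwarz and \eqref{mass},
$$S(N,t)/N\ll H^{-2^{1-r}}+\kappa^{1/2}.$$
This proves the theorem when $d'=d$.

\subsection{Translation of a row}
From now on $d'<d$. Define three functions supported on $\cM_{d'}$. With $z=\det m/N$, put
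\begin{gather*}
b_0(m)=A_{\pi'}(m)(\det m)^{(d-d')/2},\qquad b_1(m)=A_{\pi'}(m)z^{(d-d')/2}e(t\phi(z))1_{I'}(z),\\
b(m)=A_{\pi'}(m)zV(z)e(t\phi(z)).
\end{gather*}
By \eqref{multiplier}, $\theta_b(p)=V_1\theta_{b_1}(p)$ for a function $V_1$ with bounded derivatives. By \eqref{pairing}, and \eqref{coefficients} for $\pi'$,
\begin{equation}\label{unequal}
\int_{\cR_P}\langle B\theta_\pi(p),B\theta_b(p)\rangle\dd p=c_0h^{-\nu}\frac{S(N,t)}N,\qquad\int_{\cR_P}\|\theta_{b_1}(p)\|_*^2\dd p\ll h^{-\nu}.
\end{equation}
The automorphy of $\pi'$ enters through the next proposition.

\begin{prop}\label{shift}
There are differential operators $\sR_k$, linear in $k\in\R^d$ and depending on $z\in I_1$, such that
\begin{equation}\label{generator}
\sR_k=2\pi(ky^{-1})_1\Psi(z\det y)^{d'}+O\Big(\frac{|k|}{ht}\Big),
\end{equation}
and such that the following holds. Let $p\in\cR_P$ and $z=z(p)$, and suppose that $L_p$ has covering radius $O(1)$. Then for $k\in L_p$ with $|k|\ll\kappa^{1/2}$,
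$$B\theta_b(p)=e^{-i[\sR_k]/h}B\theta_b(p)+O\big(\kappa^{1/2}\|\theta_{b_1}(p)\|_*\big).$$
\end{prop}

\begin{proof}
We use primes for the objects of Section \ref{kirillov} attached to $\pi'$ and $\GL_{d'}$. If $d'=1$, a vector of $\pi'_\infty$ is a number, $W'_w$ and $\cF'_w$ both equal the constant $w$, and $\beta'_1=0$.

\emph{Rearranging the series.} Let $W=W_f$ with $f\in C_c^\infty(\BB)$. Since $\rho_d(m)=\rho_{d'}(m)(\det m)^{(d-d')/2}$ on $\cM_{d'}$,
$$\Theta_{b_0}W(p)=\sum_{m\in\cM_{d'}}\sum_\gamma\frac{A_{\pi'}(m)}{\rho_{d'}(m)}W(m\gamma p).$$
The rows of $\gamma p$ run through the bases of $L_p$ that end in $\ee$, each row being taken modulo the later ones. Fix the last $d-d'$ rows $\mathbf x=(x_{d'+1},\dots,x_d)$, and let $L_0$ be the lattice they span. Fix also a basis of $L_p/L_0$.

For $x\in P$ with last rows $\mathbf x$, let $\xi$ be its row number $d'$. Let $\bar x\in\GL_{d'}(\R)$ be the matrix of its first $d'$ rows modulo $L_0\otimes\R$, in the chosen basis. By $U$-equivariance, $W(x)$ depends only on $\bar x$ and on $\xi$ modulo $L_0$. For fixed $\xi$, the matrix $\bar x$ runs through a single coset $P'g'$. On this coset $W$ is $(U',\psi)$-equivariant and compactly supported modulo $U'$. By (K2) for $\pi'$, there is a unique smooth vector $w(\xi)\in\pi'_\infty$ such that
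\begin{equation}\label{slice}
W'_{w(\xi)}(\bar x)=W(x)
\end{equation}
for all these $x$. It depends smoothly on $\xi$. It vanishes for $\xi$ near $L_0\otimes\R$, and we extend it by zero to that subspace.

Write $m=m'\diag(l,\dots,l,1,\dots,1)$, with $l=m_{d'}$ and $m'\in\cM_{d'-1}$. Row number $d'$ of $m\gamma p$ is $l$ times a vector that is primitive in $L_p/L_0$. So it runs once through the non-zero classes $\xi\in L_p/L_0$. For fixed $\xi$, the remaining sum is over $m'$ and $U'(\Z)\backslash P'(\Z)$. It is the Fourier expansion of $\cF'_{w(\xi)}$ at a point of $l\cdot\GL_{d'}(\Z)$, so it equals $\cF'_{w(\xi)}(1)$. Put
$$\Theta^s(f)=\sum_{\mathbf x}\sum_{\xi\in L_p/L_0}\cF'_{w(\xi+sk)}(1)\qquad(0\le s\le1).$$
Since $k\in L_p$, we have shown that
\begin{equation}\label{periodic}
\Theta^1(f)=\Theta^0(f)=\Theta_{b_0}W_f(p).
\end{equation}

\emph{Moderate growth.} In a non-zero term, $(\xi+sk,\mathbf x)$ are the last rows of a matrix $na_hy$, with $n\in U$ and $y\in\BB$. After reducing $n$ modulo $U(\Z)$, these rows have length $O(h^{-d})$. The lattice $L_p$ has bounded covering radius and covolume $\asymp Y^{-d}$, and $Y\le h^{-O(1)}$. So there are $h^{-O(1)}$ non-zero terms. In each of them, $w(\xi+sk)$ is a scalar of size $h^{-O(1)}$ times a translate of $\iota'f'$, where $f'$ is the restriction of $f$ to the coset $\Omega'y$. By (K3) and \eqref{action} for $\pi'$, we get $\Theta^s(f)\ll h^{-J}\|f\|_{C^J}$ for a fixed $J$.

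\emph{The derivative in $s$.} Adding $sk$ to row $d'$ multiplies $x$ on the left by $1+s\sum_l(kx^{-1})_lE_{d'l}$. It multiplies $\bar x$ by the same expression, with the sum restricted to $l\le d'$. Differentiate \eqref{slice} and apply Lemma \ref{lie} to $\pi'$. This gives
$$W'_{\partial_kw(\xi)}(\bar x)=\sum_l(kx^{-1})_l\,(\partial_{d'l}-\beta'_l)W(x),$$
where $\beta'_l=0$ for $l>d'$. The construction makes sense for arbitrary real rows $\mathbf x$, and the left side is a $(U,\psi)$-equivariant function of $x\in P$. Evaluating at $x=a_hy$, where $(kx^{-1})_l=h^{d-l}(ky^{-1})_l$, we see that this function is $W_{\sY_kf}$, with
$$\sY_k=2\pi i\,h^{d-d'-1}\sum_l(ky^{-1})_l\,(\sQ_{d'l}-\sQ'_{d'l}).$$
Therefore $\frac{\mathrm d}{\mathrm ds}\Theta^s(f)=\Theta^s(\sY_kf)$.

\emph{Conjugating by the phase.} Put $K(y)=e(t\phi(z\det y))$, and define
$$\langle f,\theta_s\rangle=N^{-(d-d')/2}\Theta^s(Kf),\qquad\sR_k=-ihK^{-1}\sY_kK .$$
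The family $\theta_s$ is moderate, and it satisfies the equation of Lemma \ref{transport} with $\sP=\sR_k$. By \eqref{multiplier} and \eqref{periodic}, $\theta_0=\theta_1=\theta_{b_1}(p)$.

For $j<d$, conjugation by $K$ replaces $\sQ_{jj}$ by $\sQ_{jj}+ht\Psi(z\det y)$, and it fixes $\sQ_{jl}$ for $l\ne j$. The operator $\sY_k$ has order at most $d'$, and our choice of $h$ gives $h^{d-d'}=(ht)^{-d'}$. So $\sR_k=O(|k|)$. The leading symbols of the $\sQ_{d'l}-\sQ'_{d'l}$ are real, so the same count gives $\sR_k-\sR_k^*=O(|k|h)$.

Only $l=1$ can produce $d'$ factors of $ht$. If $d'=1$, the term in question is $ht\Psi$, and it comes from $\sQ_{11}$. If $d'\ge2$, it comes from $-\sQ'_{d'1}$, and it equals $(ht\Psi)^{d'}$ by \eqref{corner} for $\GL_{d'}$. This proves \eqref{generator}. Lemma \ref{transport} now gives the last assertion.
\end{proof}

\subsection{Application of Cauchy--Schwarz}
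Let $\mathfrak m'$ be the part of $\mathfrak m$ on which $u$ is primitive in $L_g$. For such a pair, $\Gamma gs_u^{-1}$ contains a unique point $p$ of $P(\Z)\backslash P$. By \eqref{unfold}, the image of $\mathfrak m'$ under $(g,u)\mapsto p$ is the measure $\mathrm dp$ on $\cR_P$. We may therefore write both integrals in \eqref{unequal} against $\mathfrak m'$. By Lemma \ref{bad}, the bad lattices contribute $O(\kappa^{1/2}h^{-\nu})$ to the first.

For good $g$, let $q(u)$ be the symbol of $[\sR_k]$ for $k=\kappa^{-1}k_gs_u^{-1}$, and put $R_u=e^{i\kappa\Op q(u)/h}$. We have $ht=t^{1-d'/d}\to\infty$. So \eqref{generator} and Lemma \ref{determinants} show that $q(u)$ satisfies the hypothesis of Proposition \ref{key}.

For $1\le j\le H$, the vector $jk_gs_u^{-1}$ lies in $L_p$ and has length $O(\kappa^{1/2})$. Proposition \ref{shift} gives
$$B\theta_b(p)=\E_{j\le H}R_u^{-j}B\theta_b(p)+O\big(\kappa^{1/2}\|\theta_{b_1}(p)\|_*\big).$$
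Insert this in \eqref{unequal}, move the average to the other side of the inner product, and apply Cauchy--Schwarz. By positivity we may then replace $\mathfrak m'$ by $\mathfrak m$. We obtain
$$\Big|\frac{S(N,t)}N\Big|^2\ll\kappa+h^\nu\int_{g\text{ good}}\Big\|\E_{j\le H}R_u^jB\theta_\pi(gs_u^{-1})\Big\|^2\dd\mathfrak m .$$
Expand the square. By \eqref{mass}, the diagonal terms contribute $O(1/H)$. In every other term, the sum over $u$ is that of Proposition \ref{key}, with $\pi_1=\pi$ and $V_1=1$. By \eqref{mass} again, these terms contribute $O(H^{-2^{1-r}})$. Hence $S(N,t)\ll NH^{-2^{-r}}$, which completes the proof of Theorem \ref{main}.\qed

\section{Examples}\label{examples}
We begin with the two examples of the introduction. For $\phi(z)=c\log z$ with $c\ne0$, the function $\phi^\sharp$ is a non-zero multiple of $x^{-d}$ or of $\log x$. So $\phi$ is $r$-regular for every $r\ge2$.

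For $\phi(z)=cz^\beta$ with $c\beta\ne0$, the function $\phi^\sharp$ is a non-zero multiple of $x^{d(d'\beta-1)}$ if $d'<d$, and of $x^{d\beta}$ if $d'=d$. So $\phi$ is $r$-regular for every $r\ge2$, unless this exponent is a non-negative integer. If $d\ge3$ and $0<\beta<1/\alpha$, the first exponent is negative and the second lies in $(0,1)$. Taking $t=N^\beta$ and $r$ large gives the following.

\begin{prop}
Let $d\ge3$, $c\ne0$ and $0<\beta<\frac2{d'(d-1)}$. Then for some $\eta>0$,
$$\sum_n\lambda(n)e(cn^\beta)V(n/N)\ll N^{1-\eta}.$$
\end{prop}

For analytic phases, the regularity condition is needed only in a weak form.

\begin{prop}\label{analytic}
Let $\phi$ be real analytic on $I'$, and suppose that $\phi^\sharp$ is not a polynomial. For every $\epsilon>0$ there is $\eta>0$ such that $S(N,t)\ll Nt^{-\eta}$ for $N\ge t^{\alpha+\epsilon}$.
\end{prop}

\begin{proof}
At each point, infinitely many derivatives of $\phi^\sharp$ are non-zero. So each point of $I$ has a neighbourhood on which $\phi$ is $r$-regular for some $r\ge\max(2,2d^2/\epsilon)$. Split $V$ by a finite partition of unity and apply Theorem \ref{main}.
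\end{proof}

The first example in \cite{Pey} is the Bessel function $F_{it}(x)=t^{1/2}\Gamma(\frac12+it)J_{it}(x)$.

\begin{prop}
For every $\epsilon>0$ there is $\eta>0$ such that, for $N\ge t^{\alpha+\epsilon}$,
$$\sum_n\lambda(n)F_{it}(tn/N)V(n/N)\ll Nt^{-\eta}.$$
\end{prop}

\begin{proof}
Stirling's formula and Debye's expansion \cite[\S7.13.2]{Erd} give, uniformly for $z\in I$,
$$F_{it}(tz)=c_t(1+z^2)^{-1/4}e(t\phi(z))+O(1/t),$$
where $|c_t|=1$ and $2\pi z\phi'(z)=(1+z^2)^{1/2}$. The function $\phi^\sharp$ is unbounded as $x\to0$, so it is not a polynomial. Apply Proposition \ref{analytic} and \eqref{trivial}.
\end{proof}

Linear phases are not covered by these results, since $\phi^\sharp$ is then a polynomial.

\section{Growth and coefficient sums}
In this section we write $L(s)=L(s,\pi\times\pi')$.

\begin{proof}[Proof of Theorem \ref{growth}]
Let $w$ be smooth, equal to $1$ on $[0,1]$ and zero beyond $2$. Put $X=|t|^{2D}$. For $\frac34\le\sigma<1$, a contour shift to the critical line and the convexity bound give
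$$L(\sigma+it)=\sum_n\lambda(n)n^{-\sigma-it}w(n/X)+O(1).$$
Split the sum smoothly into dyadic ranges. Use \eqref{trivial} for $N\le|t|^{\alpha+\epsilon}$. For larger $N$ use Theorem \ref{main}, with a fixed $r\ge\max(2,2d^2/\epsilon)$. The result is
$$L(\sigma+it)\ll|t|^{(\alpha+\epsilon)(1-\sigma)}+X^{1-\sigma}|t|^{-\delta},$$
and the last term is bounded if $1-\sigma\le\delta/(2D)$.

The growth exponent of $L$ is a convex function of $\sigma$. It equals $D/2$ at $0$ and vanishes at $1$. Since $\alpha<D/2$, it lies strictly below the chord at one interior point, and therefore at every interior point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{landau}]
Let $\eta_0>0$ be small, and put
$$T_0=x^{\frac2{D+1}-\eta_0},\qquad T=x^{\frac2{D+1}+\eta_0}.$$
Let $w$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1-1/T]$ and zero beyond $1+1/T$, with $w^{(j)}\ll T^j$. On the line $s=-\frac12+i\tau$, its Mellin transform satisfies
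$$\partial_\tau^j\tilde w(s)\ll_{j,J}|s|^{-1-j}(1+|\tau|/T)^{-J}.$$
Shifting the contour to this line and using the functional equation, we get
\begin{multline*}
\sum_n\lambda(n)w(n/x)=\tilde w(1)\,x\Res_{s=1}L(s)+O(1)\\
+\sum_n\frac{\overline{\lambda(n)}}n\,\frac1{2\pi i}\int_{(-1/2)}\tilde w(s)\gamma(s)(nx)^s\dd s .
\end{multline*}
By Stirling's formula, for $|\tau|\ge1$ the ratio of gamma factors has the form
$$\gamma(s)=|\tau|^D\exp\Big(-iD\tau\log\frac{|\tau|}{2\pi e}\Big)\gamma_0(\tau),\qquad\gamma_0^{(j)}(\tau)\ll|\tau|^{-j}.$$
The range $|\tau|\ll1$ contributes $O(1)$. Split the rest smoothly into dyadic ranges $\pm\tau\asymp t$. The phase is stationary at $|\tau|=2\pi(nx)^{1/D}$. By stationary phase with parameters \cite{KPY}, each range contributes
$$\ll1+\frac{t^{(D-1)/2}}{(1+t/T)^J}\cdot\frac1N\Big|\sum_n\overline{\lambda(n)}\,e\big(\pm Dt(n/N)^{1/D}\big)V(n/N)\Big|,\qquad N=\frac{t^D}x,$$
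where $V$ has bounded derivatives and is supported in a fixed interval.

For $t\le T_0$ we use \eqref{trivial}. If $t>T_0$ and $\eta_0$ is small, then
$$N\ge t^{(D-1)/2-1/4}\ge t^{\alpha+1/4},$$
because $(D-1)/2-\alpha=(d'-1)/2\ge1/2$. For the phase $\pm Dz^{1/D}$, the function $\phi^\sharp$ is a multiple of $x^{1-d}$ or of $x^{1/d}$. So Theorem \ref{main} applies with $r=8d^2$. Since $\tilde w(1)=1+O(1/T)$, we obtain
$$\sum_n\lambda(n)w(n/x)-x\Res_{s=1}L(s)\ll\frac xT+T_0^{(D-1)/2}+T^{(D-1)/2-\delta}\ll x^{\frac{D-1}{D+1}-\eta_0},$$
provided that $\eta_0$ is small in terms of $d$.

It remains to remove $w$. If $\lambda(n)\ll n^\epsilon$, this costs $O(x^{1+\epsilon}/T)$. If $\pi'=\tilde\pi$, the coefficients are non-negative, and we bound the sharp cut-off from above and below by two choices of $w$. This proves the theorem in that case. It also shows that
$$\sum_{|n-x|\le x/T}\lambda_{\pi\times\tilde\pi}(n)\ll x^{\frac{D-1}{D+1}-\eta_0}.$$
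For general $\pi'$ with $d'=d$, formula \eqref{coefficients} gives $2|\lambda(n)|\le\lambda_{\pi\times\tilde\pi}(n)+\lambda_{\pi'\times\tilde\pi'}(n)$. So the last bound controls the cost of removing $w$. The theorem follows with $\eta=\eta_0/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agg} K. Aggarwal, A new subconvex bound for $\GL(3)$ $L$-functions in the $t$-aspect, \emph{Int. J. Number Theory} 17 (2021).
\bibitem{Bar} E. M. Baruch, A proof of Kirillov's conjecture, \emph{Ann. of Math.} 158 (2003).
\bibitem{Ber} V. Bergelson, Weakly mixing PET, \emph{Ergodic Theory Dynam. Systems} 7 (1987).
\bibitem{BR} J. Bernstein and A. Reznikov, Sobolev norms of automorphic functionals, \emph{Int. Math. Res. Not.} (2002).
\bibitem{Blo} V. Blomer, Epstein zeta-functions, subconvexity, and the purity conjecture, \emph{J. Inst. Math. Jussieu} 19 (2020).
\bibitem{BJN} V. Blomer, S. Jana and P. D. Nelson, The Weyl bound for triple product $L$-functions, \emph{Duke Math. J.} 172 (2023).
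\bibitem{Erd} A. Erd\'elyi et al., \emph{Higher transcendental functions}, vol. II, McGraw-Hill, 1953.
\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, Algebraic twists of modular forms and Hecke orbits, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{FI} J. B. Friedlander and H. Iwaniec, Summation formulae for coefficients of $L$-functions, \emph{Canad. J. Math.} 57 (2005).
\bibitem{HMQ} R. Holowinsky, R. Munshi and Z. Qi, Beyond the Weyl barrier for $\GL(2)$ exponential sums, arXiv:2104.05157.
\bibitem{Hua} B. Huang, On the Rankin--Selberg problem, \emph{Math. Ann.} 381 (2021).
\bibitem{HSZ} B. Huang, Q. Sun and H. Zhang, Analytic twists of $\GL_2\times\GL_2$ automorphic forms, arXiv:2108.09410.
\bibitem{Jac} H. Jacquet, Distinction by the quasi-split unitary group, \emph{Israel J. Math.} 178 (2010).
\bibitem{JS} H. Jacquet and J. A. Shalika, On Euler products and the classification of automorphic representations I, II, \emph{Amer. J. Math.} 103 (1981).
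\bibitem{Jut} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Institute Lectures 80, Springer, 1987.
\bibitem{KPY} E. M. K{\i}ral, I. Petrow and M. P. Young, Oscillatory integrals with uniformity in parameters, \emph{J. Th\'eor. Nombres Bordeaux} 31 (2019).
\bibitem{Kos} B. Kostant, On Whittaker vectors and representation theory, \emph{Invent. Math.} 48 (1978).
\bibitem{KMS} S. Kumar, K. Mallesham and S. K. Singh, Non-linear additive twist of Fourier coefficients of $\GL(3)$ Maass forms, preprint (2019).
\bibitem{LS} Y. Lin and Q. Sun, Analytic twists of $\GL_3\times\GL_2$ automorphic forms, arXiv:1912.09772.
\bibitem{Mun} R. Munshi, The circle method and bounds for $L$-functions III: $t$-aspect subconvexity for $\GL(3)$ $L$-functions, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{Nel} P. D. Nelson, Bounds for standard $L$-functions, arXiv:2109.15230.
\bibitem{NV} P. D. Nelson and A. Venkatesh, The orbit method and analysis of automorphic forms, \emph{Acta Math.} 226 (2021).
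\bibitem{Pey} A. Peyrot, Analytic twists of modular forms, arXiv preprint (2016).
\bibitem{Ven} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, \emph{Ann. of Math.} 172 (2010).
\bibitem{Yang} L. Yang, Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $\GL(n+1)\times\GL(n)$, arXiv:2309.07534.
\bibitem{Zwo} M. Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
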